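\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\bG}{\mathbf G}\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}\newcommand{\bL}{\mathbf L}
\newcommand{\bH}{\mathbf H}\newcommand{\bM}{\mathbf M}
\newcommand{\cC}{\mathcal C}\newcommand{\cM}{\mathcal M}
\newcommand{\RG}{\mathrm R\Gamma_c}\newcommand{\GG}{\mathrm G\Gamma_c}

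\begin{document}

\title[Puig's Finiteness Conjecture for $2$-blocks]{Splendid Morita equivalences for $2$-blocks with arbitrary defect groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Puig's Finiteness Conjecture for the prime $2$: the $2$-blocks of finite groups with a given defect group fall into finitely many splendid Morita equivalence classes. For odd primes we prove the conjecture for blocks of maximal defect, in particular for principal blocks, and for finite reductive groups of bounded rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $\ell$ be a prime and $P$ a finite $\ell$-group. Puig's Finiteness Conjecture \cite[(38.6)]{The95} asserts that the blocks of finite groups with defect group $P$ have only finitely many source algebras, up to isomorphism of interior $P$-algebras. Equivalently, they fall into finitely many \emph{splendid Morita equivalence} classes. For arbitrary blocks this is known if $P$ is cyclic \cite{Lin96} or a Klein four group \cite{CEKL11}. It is also known for special classes of groups, such as $\ell$-soluble and symmetric groups; see \cite{Pui94, HK05} and the account in \cite{KLTY26}.

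Koshitani, Lassueur and Sambale \cite{KLS20} classified the principal blocks with semidihedral defect groups up to splendid Morita equivalence. Together with \cite{KL20a,KL20b}, this gave the conjecture for principal blocks of tame representation type. Recently, Koshitani, Lassueur, Tuvay and Y{\i}lmaz \cite{KLTY26} treated the blocks of maximal defect with dihedral defect groups. The weaker conjecture of Donovan, which concerns ordinary Morita equivalence, was completed for tame blocks over a field in \cite{EEKLS26}, and a proof in general is given in the preprints \cite{OAI26}. These results on Donovan's Conjecture do not bound source algebras, and we do not use them.

The purpose of this article is to free the finiteness statement of \cite{KLS20} from its hypotheses on the block and on the defect group.

\begin{Theorem}\label{Main}
Let $k$ be an algebraically closed field of characteristic $\ell>0$, let $P$ be a finite $\ell$-group and let $a\geq 0$. The blocks of $kG$ with defect groups isomorphic to $P$ fall into finitely many splendid Morita equivalence classes in each of the following cases:
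\begin{enumerate}
\item[\rm(a)] $\ell=2$ and $G$ runs through all finite groups;
\item[\rm(b)] $\ell$ is arbitrary and $G$ runs through all finite groups with $|G|_\ell\leq\ell^a$;
\item[\rm(c)] $\ell$ is arbitrary and $G$ runs through the groups $\bG^F$, where $\bG$ is a connected reductive group of dimension at most $a$ in a characteristic other than $\ell$, and $F$ is a Steinberg endomorphism.
\end{enumerate}
\end{Theorem}

Splendid Morita equivalences lift, so the same holds over a complete discrete valuation ring with residue field $k$. We record two special cases.

\begin{Corollary}
Puig's Finiteness Conjecture holds for all blocks of tame representation type. For every prime, it holds for the blocks of maximal defect, and in particular for principal blocks.
\end{Corollary}

The conjecture for arbitrary blocks in odd characteristic is not proved here. Also, unlike \cite{KLS20,KLTY26}, we do not list the equivalence classes. Parts (a) and (b) depend on the classification of finite simple groups.

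The main new step is Theorem~\ref{thm:rank}, which bounds the lengths of trivial source modules for a finite reductive group extended by an $\ell$-group of automorphisms. An $\ell$-subgroup need not normalize a Borel subgroup, and we therefore use varieties which interpolate between a Deligne--Lusztig variety and the algebraic group itself. The argument builds on work of Rickard \cite{Ric94}, Bonnaf\'e--Rouquier \cite{BR03} and Bonnaf\'e--Dat--Rouquier \cite{BDR17}. The use of minimal Weyl group elements to bound decomposition numbers is familiar from work of Dudas; see \cite{Dud17}. The Cartan bound in Proposition~\ref{prop:DL}(a) is also obtained in \cite{OAI26}, by means of tilting sheaves. Our reduction to quasi-simple groups follows the pattern of \cite{Duv04,Sal08}. For the relation between Puig's conjecture and Feit's conjecture on sources, see \cite{DM12}.

\section{Notation and quoted results}

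We fix $\ell$ and $k$. Modules are finitely generated left modules, and \emph{length} means composition length. We write $P(S)$ for the projective cover of a simple module $S$, and $M\mid M'$ if $M$ is a direct summand of $M'$. A quantity is \emph{bounded} if it is bounded above by a function of $\ell$ and the parameters named in the statement being proved. For standard block theory, including Green's indecomposability theorem and the Fong reductions, we refer to \cite{Lin18,The95}.

\subsection{Blocks}\label{ss:blocks}
Let $B$ be a block of $kG$ of defect at most $d$, with defect group $P$. By Brauer--Feit, the number of its irreducible characters is bounded in terms of $d$. So is the number of conjugacy classes of $\ell$-subgroups $R$ with $\Br_R(1_B)\neq0$. If $C_G(R)\leq H\leq N_G(R)$, then $\Br_R(1_B)$ is a sum of boundedly many blocks of $kH$, all of defect at most $d$.

A source algebra $A=iBi$ has a $P\times P$-stable basis with twisted diagonal stabilizers. The algebra $A^P$ is local, $\Br_P(i)\ne0$, and the multiplication map $A\otimes_{kP}A\to A$ splits as a map of $(A,A)$-bimodules \cite[\S6.4]{Lin18}.

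\subsection{Complexes of $\ell$-permutation modules}\label{ss:perm}
Let $M$ be an $\ell$-permutation $kG$-module and $M(R)$ its Brauer construction. The indecomposable summands of $M$ with vertex $R$ correspond bijectively to the indecomposable projective summands of the $k[N_G(R)/R]$-module $M(R)$ \cite{Bro85}. A map of $\ell$-permutation modules which is surjective on all Brauer constructions splits \cite{Bou98}. Hence, if all Brauer constructions of a bounded complex of $\ell$-permutation modules have their cohomology in a given interval of degrees, the complex is homotopy equivalent to one concentrated in that interval.

A bounded complex $X$ is \emph{reduced} if it has no non-zero contractible summand. If $X$ is a reduced complex of $\ell$-permutation modules, then no contractible summand of $X(R)$ involves a projective $k[N_G(R)/R]$-module. If $X$ is reduced and $Q$ is a projective summand of $X^i$, then
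\begin{equation}\label{eq:head}
\text{the head of $Q$ is a quotient of $X^i/\mathrm{im}\,d^{i-1}$, and the socle of $Q$ lies in $\ker d^i$.}
\end{equation}
Indeed, otherwise a component of the differential would split.

If $G$ acts on a quasi-projective variety $Y$ in characteristic other than $\ell$, then $\RG(Y,k)$ is represented by a bounded complex $\GG(Y)$ of $\ell$-permutation modules whose vertices fix points of $Y$. Moreover $\GG(Y)(R)\simeq\GG(Y^R)$ in the homotopy category \cite{Ric94}.

\subsection{Sources}\label{ss:sources}
By a \emph{torsion module} for an $\ell$-group $D$ we mean an indecomposable endo-permutation $kD$-module with vertex $D$ whose class in the Dade group has finite order. The Dade group is finitely generated, so torsion modules have dimension bounded in terms of $|D|$. A class has finite order if its deflation-restriction to every section $C_\ell\times C_\ell$ is trivial \cite[Theorem~13.1]{CT05}. The sources of the simple modules of an $\ell$-soluble group are torsion modules, by results of Puig and Feit; see \cite[\S30]{The95} and \cite[Proposition~4.4]{BK06}.

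If an $\ell$-group $D$ acts on a group $N$ and fixes a simple $kN$-module $S$, then $S$ extends uniquely to $N\rtimes D$. We write $S_D$ for the restriction of this extension to $D$.

Let $N\trianglelefteq G$ and let $S$ be a simple $kG$-module. By Clifford theory $S=\Ind_I^G(\tilde S_0\otimes S')$. Here $S_0$ is a simple $kN$-module with stabilizer $I$, $\tilde S_0$ is a projective extension of $S_0$ to $I$, and $S'$ is a simple module for a central $\ell'$-extension of $I/N$. Thus $S$ has a vertex $D\leq I$ and a source $X$ with
\begin{equation}\label{eq:cliff}
X\mid (S_0)_D\otimes\Res_D S'.
\end{equation}
By Mackey's formula, the indecomposable summands of the restriction of $S$ to any $\ell$-subgroup $R$ have dimension at most $|R|\dim X$.

\section{Source algebras and sources of simple modules}

The first two lemmas are due to Puig (see \cite[\S38]{The95} and \cite{Pui01}). We include proofs.

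\begin{Lemma}\label{lem:rigid}
Up to isomorphism, only finitely many interior $P$-algebras of a given dimension are source algebras of blocks with defect group $P$.
\end{Lemma}

\begin{proof}
There are finitely many possibilities for the underlying permutation $(kP,kP)$-bimodule $M$, so we fix $M$. The smooth group $\Aut(M)$ acts on the affine scheme of associative bimodule maps $M\otimes_{kP}M\to M$. At a point given by a source algebra $A$, the tangent space consists of the $2$-cocycles in the Hochschild complex of $A$ relative to $kP$, and the coboundaries are tangent to the orbit. As $A\otimes_{kP}A\to A$ splits, every such cocycle is a coboundary. So the orbit is open, and there are only finitely many open orbits. Finally, an algebra isomorphism which is a bimodule map is an isomorphism of interior $P$-algebras.
\end{proof}

\begin{Lemma}\label{lem:central}
Let $Z$ be a central $\ell$-subgroup of $G$ and $\bar G=G/Z$. The image $\bar i$ of a source idempotent $i\in(kG)^P$ is a source idempotent. Hence $\dim ikGi=|Z|\dim\bar ik\bar G\bar i$.
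\end{Lemma}

\begin{proof}
Let $Z\leq R\leq P$. The module $kC_G(R)\Br_R(i)$ for $C_G(R)\rtimes (N_P(R)/R)$ is the Brauer construction at $\Delta R$ of the indecomposable $k[G\times P]$-module $kGi$. So it has no projective summand if $R<P$, and it is indecomposable projective if $R=P$. It is free over $kZ$, so its module of $Z$-coinvariants has the same properties modulo $Z$. The Brauer construction of $k\bar G\bar i$ at $\Delta\bar R$ is induced from these coinvariants, and $C_G(R)/Z$ is normal of $\ell$-power index in $C_{\bar G}(\bar R)$. By Green's theorem and \S\ref{ss:perm}, $k\bar G\bar i$ is indecomposable with vertex $\Delta\bar P$. The last assertion holds because $ikGi$ is free over $kZ$.
\end{proof}

\begin{Proposition}\label{prop:feit}
Let $\mathcal G$ be a class of finite groups closed under subgroups and quotients. Suppose that, for blocks of groups in $\mathcal G$, the Loewy length and the dimensions of the sources of the simple modules are bounded in terms of the defect. Then Puig's Finiteness Conjecture holds for $\mathcal G$.
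\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:rigid} it suffices to bound $\dim A$, where $A=iBi$ is a source algebra of a block of $G\in\mathcal G$ of defect at most $d$. We use induction on $d$ and may assume that the defect group $P$ is non-trivial. By Lemma~\ref{lem:central}, a bound is available for groups with a non-trivial central $\ell$-subgroup.

For $1\neq R\leq P$ let $\nu(R)$ be the number of terms in a primitive decomposition of $\Br_R(i)$ in $kC_G(R)$. We bound $\nu(R)$ by downward induction, starting from $\nu(P)=1$. Let $R<P$, put $N=N_P(R)$, and write $\Br_R(i)$ as a sum of orthogonal primitive idempotents $j$ of $A(R)^N$. The ideal $\Tr_R^N(A(R))=\Br_R(\Tr_R^P(A^R))$ is nilpotent, because $A^P$ is local and $\Br_P(i)\neq0$. So each $j$ satisfies $\Br_{R'}(j)\ne0$ for some $R<R'\leq N$, and there are at most $\sum_{R'>R}\nu(R')$ of them.

Put $H=C_G(R)N$. By Green's theorem $j$ remains primitive in $(kH)^N$. It is therefore a sum of at most $|N|$ idempotents, each conjugate to an idempotent in a source algebra of a block of $kH$ of defect at most $d$ \cite[\S\S18, 23]{The95}. This source algebra has bounded dimension, since $1\neq R\cap Z(N)\leq Z(H)$. Hence $\nu(R)$ is bounded.

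Now consider a $P\times P$-stable basis of $A$. Every non-regular orbit contains an element fixed by a pair $(u,v)$ of elements of order $\ell$, with $u=gvg^{-1}$ for some $g\in G$. The number of basis elements fixed by $(u,v)$ is
\[\dim\ \Br_{\langle u\rangle}(i)\,kC_G(u)\,g\Br_{\langle v\rangle}(i).\]
This is at most $\nu(\langle u\rangle)\nu(\langle v\rangle)$ times a Cartan invariant of a block of $C_G(u)$ of defect at most $d$. As $u$ is central in $C_G(u)$, the number of non-regular orbits is bounded.

Let $S$ be a simple $B$-module. The $kP$-module $iS$ has no free summand, because $\Tr_1^P(\End_k(iS))$ is the image of the nilpotent ideal $\Tr_1^P(A)$ of $A^P$. On the other hand, $iS\mid A\otimes_{kP}X$ for some indecomposable $kP$-summand $X$ of $iS$, and $\dim X$ is bounded by hypothesis. The regular orbits contribute free $kP$-modules to $A\otimes_{kP}X$, and every other orbit contributes dimension at most $|P|\dim X$. So $\dim iS$ is bounded.

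For simple $B$-modules $S$ and $T$, the space $\Ext^1_A(iS,iT)$ embeds in $\Ext^1_{kP}(iS,iT)$ and so has bounded dimension. Thus the quiver of $A$, its Loewy length and the dimensions of its simple modules are bounded. Hence so is $\dim A$.
\end{proof}

\section{The cohomology of Deligne--Lusztig varieties}

In this section and the next, $\bG$ is a connected reductive group over $\overline{\mathbb F}_p$ with $p\neq\ell$, $F$ is a Steinberg endomorphism, and $G=\bG^F$. Fix an $F$-stable Borel subgroup $\bB=\bT\bU$ with $F$-stable maximal torus $\bT$, and let $W$ be the Weyl group, with length function $l$. For $w\in W$ the variety
\[Y(w)=\{g\bU\mid g^{-1}F(g)\in\bU\dot w\bU\}\]
has dimension $l(w)$ and carries commuting actions of $G$ and $T_w=\bT^{wF}$. Let $\cC_w$ be the reduced complex of projective $kG$-modules representing $\RG(Y(w),k)$. For $\theta:T_w\to k^\times$ put
\[\cM_{w,\theta}=\RG(Y(w),k)\otimes^{\mathbb L}_{kT_w}\theta .\]
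We use two theorems of Bonnaf\'e and Rouquier \cite[\S\S8, 9]{BR03}.
\begin{itemize}
\item For every simple $kG$-module $S$, the module $P(S)$ occurs in some $\cC_w$. Let $\lambda(S)$ be the least length of such a $w$. If $l(w)=\lambda(S)$, then $P(S)$ can occur in $\cC_w$ only in degree $l(w)$.
\item The complex $\cM_{w,\theta}$ lies in the Lusztig series of $\theta$. In particular, for given $w$ and a given block $b$, there are at most $|W|$ characters $\theta$ with $b\cM_{w,\theta}\neq0$.
\end{itemize}

The next lemma refines the stratification argument of \cite[\S6]{DL76}. We turn left modules into right modules by inversion.

\begin{Lemma}\label{lem:mackey}
The dimension of $H^*(\cC_v\otimes_{kG}\cM_{w,\theta})$ is bounded in terms of $\dim\bG$.
\end{Lemma}

\begin{proof}
Up to a shift we may replace $Y(v)$ and $Y(w)$ by their preimages in $\bG$, on which $G$ acts freely. The quotient of the product of these preimages by $G$ is
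\[\Sigma=\{(x,x',y)\in\bU\dot v\bU\times\bU\dot w\bU\times\bG\mid xF(y)=yx'\}.\]
We have to bound the cohomology of $\RG(\Sigma,k)\otimes^{\mathbb L}_{kT_w}\theta$. Stratify $\Sigma$ by the Bruhat cell $\bB\dot n\bB$ of $y=u\dot ntu'$. Replacing $x$ by $u^{-1}xF(u)$ shows that the stratum is a $T_w$-equivariant bundle of affine spaces over
\[\{(x,t)\in\bU\dot v\bU\times\bT\mid \dot n^{-1}xF(\dot n)\in\bU\, t\dot wF(t)^{-1}\,\bU\}.\]
This variety is a $T_w$-torsor over
\[\Omega=\{x\in\bU\dot v\bU\mid\dot n^{-1}xF(\dot n)\in\bB\dot w\bB\},\]
obtained by pulling back a Lang isogeny of $\bT$ along a morphism $\tau:\Omega\to\bT$. So it suffices to bound $H^*_c(\Omega,\tau^*\mathcal L)$ for a Kummer local system $\mathcal L$ of rank one on $\bT$.

Concatenate reduced expressions of $v$ and $F(n)$ to a word $s_1\cdots s_m$. Then $\Omega$ is the product of an affine space and the variety
\[\{(a_1,\dots,a_m)\in\mathbb A^m\mid\dot n^{-1}x_{s_1}(a_1)\dot s_1\cdots x_{s_m}(a_m)\dot s_m\in\bB\dot w\bB\},\]
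where the $x_{s}$ parametrize the simple root subgroups. We prescribe the Bruhat cells of all partial products, as in \cite{Deo85}. After an affine change of the variable $a_i$, depending on the earlier variables, each step either imposes no condition or imposes $a_i=0$ or $a_i\neq0$. This stratifies $\Omega$ into at most $2^m$ pieces of the form $\mathbb A^r\times\mathbb G_m^c$. On such a piece $\tau$ is a translate of a monomial map. So $\tau^*\mathcal L$ is an external product of Kummer systems, and its cohomology has dimension at most $2^c$.
\end{proof}

\begin{Proposition}\label{prop:DL}
Let $b$ be a block of $kG$ of defect at most $d$. The following are bounded in terms of $\dim\bG$ and $d$:
\begin{enumerate}
\item[\rm(a)] the Cartan invariants of $b$;
\item[\rm(b)] $|T_v|_\ell$, if $P(S)$ occurs in $\cC_v$ and $l(v)=\lambda(S)$ for a simple module $S$ in $b$;
\item[\rm(c)] the length of $H^*(b\cM_{w,\theta})$, for all $w$ and $\theta$.
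\end{enumerate}
\end{Proposition}

\begin{proof}
The Euler characteristic of $\cC_v$ is the virtual projective character $\sum_\psi R_v(\psi)$, the sum of the Deligne--Lusztig characters over $\psi\in\mathrm{Irr}(T_v)$. An irreducible character occurs in at most $|W|$ of the $R_v(\psi)$, with multiplicity at most $|W|$ in absolute value. So the Euler characteristic of $b\cC_v$ has bounded norm.

Let $S$ and $v$ be as in (b). Since $P(S)$ occurs in a single degree, it has a non-zero coefficient in this Euler characteristic. Hence some $bR_v(\psi)$ is non-zero on $\ell$-regular elements. Then $bR_v(\psi\eta)\neq0$ for every $\eta$ of $\ell$-power order, as these characters agree on $\ell$-regular elements. So $|T_v|_\ell\leq|W|\,|\mathrm{Irr}(b)|$, which proves (b). The Euler characteristic of $\cC_v$ is integer-valued, so $P(S^*)$ occurs in it as well. By symmetry $\lambda(S^*)=\lambda(S)$.

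Consider the simple modules $S$ in $b$ and in the dual block. We prove by induction on $n=\lambda(S)$ that
\begin{enumerate}
\item[(i)] the ordinary character of $P(S)$ has bounded norm, and
\item[(ii)] the multiplicity of $S$ in $H^*(\cM_{w,\theta})$ is bounded for all $w$ and $\theta$.
\end{enumerate}
Since $n\leq\dim\bG$, this gives (a) and (c). Call the simple modules with $\lambda<n$, and their projective covers, \emph{old}. Choose $v$ as in (b), and let $\cC$ be the component of $\cC_v$ in the block of $S$. All indecomposable summands of $\cC^i$ are old for $i\neq n$.

The complex $\cC_v$ is an iterated extension of the $\cM_{v,\theta}$, each occurring $|T_v|_\ell$ times, and at most $|W|$ characters $\theta$ contribute to $\cC$. By (b) and (ii), old simple modules have bounded multiplicity in $H^*(\cC)$. By (i) they have bounded multiplicity in old projective modules. For $i>n$, \eqref{eq:head} shows that the number of indecomposable summands of $\cC^i$ is at most the number of old composition factors of $H^i(\cC)\oplus\cC^{i+1}$. So it is bounded, by downward induction on $i$. For $i<n$ we argue upwards, using socles. As the Euler characteristic of $\cC$ has bounded norm, so has the character of $\cC^n$. This proves (i) for $S$.

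For a simple module $T$, the dimension of $H^*(P(T)\otimes_{kG}\cM_{w,\theta})$ is the multiplicity of $T^*$ in $H^*(\cM_{w,\theta})$. Duals of old modules are old, so $\cC^i\otimes_{kG}\cM_{w,\theta}$ has cohomology of bounded dimension for $i\neq n$. By Lemma~\ref{lem:mackey} the same holds for $\cC\otimes_{kG}\cM_{w,\theta}$, and therefore for $\cC^n\otimes_{kG}\cM_{w,\theta}$. This proves (ii) for $S^*$. Since $\lambda(S^*)=n$, we may exchange $S$ and $S^*$.
\end{proof}

Let $\bV\bL$ be a parabolic subgroup of $\bG$ with unipotent radical $\bV$ and $F$-stable Levi complement $\bL$. For an $F$-stable closed connected subgroup $\bH$ with $[\bL,\bL]\leq\bH\leq\bL$, put
\[Y(\bV,\bH)=\{g\bV\in\bG/\bV\mid g^{-1}F(g)\in\bV\,\bH\,F(\bV)\}.\]
If $\bL$ is a torus and $\bH=1$, this is one of the varieties $Y(w)$. If $\bH=\bG$, it is $\bG$.

\begin{Corollary}\label{cor:Y}
The length of $bH^*_c(Y(\bV,\bH),k)$ is bounded in terms of $\dim\bG$, the defect of $b$ and $|(\bL/\bH)^F|_\ell$.
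\end{Corollary}

\begin{proof}
Choose an $F$-stable Borel subgroup $\bT'\bU_\bL$ of $\bL$ with $\bT'$ $F$-stable, and put $\bU'=\bU_\bL\bV$ and $\bT_1=\bT'\cap\bH$. Then $Y(\bV,\bH)$ is a bundle of affine spaces over its image in $\bG/\bU'$. The Bruhat decomposition of $\bH$ stratifies this image by the varieties
\[\{g\bU'\mid g^{-1}F(g)\in\bU'\bT_1\dot xF(\bU')\},\qquad \dot x\in N_\bH(\bT'),\]
one for each element of the Weyl group of $\bL$. By Lang's theorem such a stratum is isomorphic to $Y(w)\times_{T_w}\tilde\bT$ for some $w$, where $T_w$ is identified with $\bT'^{xF}$ and
\[\tilde\bT=\{t\in\bT'\mid t^{-1}\dot xF(t)\dot x^{-1}\in\bT_1\}.\]
The group $\tilde\bT$ has identity component $\bT_1$, and $T_w$ maps onto $\tilde\bT/\bT_1\cong(\bL/\bH)^F$. So each $\theta$ has multiplicity at most $2^{\dim\bT_1}|(\bL/\bH)^F|_\ell$ in $H^*_c(\tilde\bT,k)$. The cohomology complex of the stratum is thus an iterated extension of shifts of the $\cM_{w,\theta}$, each occurring a bounded number of times. At most $|W|$ characters $\theta$ contribute to $b$, and Proposition~\ref{prop:DL}(c) applies.
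\end{proof}

\section{Proof of Theorem \ref{Main}{\rm(c)}}

Let $\Gamma$ be a finite group containing $G=\bG^F$ as a normal subgroup of $\ell$-power index $m$. Assume that $\Gamma$ acts on $\bG$ by automorphisms of algebraic groups which commute with $F$, that this action extends the conjugation action of $\Gamma$ on $G$, and that $G$ acts on $\bG$ by conjugation. Let $B$ be a block of $k\Gamma$ of defect at most $d$. A $B$-module is \emph{admissible} if it is an $\ell$-permutation module whose restriction to $G$ is projective. Its vertices then meet $G$ trivially.

Let $R\leq\Gamma$ be an $\ell$-subgroup with $R\cap G=1$. The group $\bG_R=C_\bG(R)^\circ$ is reductive, and $C_\bG(R)/\bG_R$ is an $\ell$-group of order bounded in terms of $\dim\bG$ and $|R|$. Both facts follow by induction on $|R|$ from the case of one semisimple automorphism \cite[\S1]{DM94}. Hence the pair $(\bG_R,N_\Gamma(R)/R)$ satisfies the same assumptions as $(\bG,\Gamma)$, with a bounded index in place of $m$. Brauer constructions of admissible modules are direct sums of admissible modules for this pair.

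\begin{Theorem}\label{thm:rank}
With this notation the following hold.
\begin{enumerate}
\item[\rm(a)] The length of an indecomposable admissible module is bounded in terms of $\dim\bG$, $m$ and $d$.
\item[\rm(b)] Let $X$ be a reduced complex of admissible modules in degrees $0,\dots,e$. Suppose that, for every $\ell$-subgroup $R\leq\Gamma$, the $kC_G(R)$-module $H^*(X(R))$ has length at most $e$. Then the length of $\bigoplus_i X^i$ is bounded in terms of $\dim\bG$, $m$, $d$ and $e$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We prove both parts by induction on $(\dim\bG,m)$, ordered lexicographically. The indecomposable projective $B$-modules have bounded length by Proposition~\ref{prop:DL}(a).

\smallskip\noindent
\textbf{Claim 1.} \emph{A complex $X$ as in {\rm(b)} has boundedly many non-projective indecomposable summands in its terms.}

By \S\ref{ss:blocks} there are boundedly many classes of vertices $R\neq1$ to consider. By \S\ref{ss:perm}, the number of summands with vertex $R$ is the number of projective summands in the reduced form of $X(R)$. The pair $(\bG_R,N_\Gamma(R)/R)$ precedes $(\bG,\Gamma)$ in the induction, since either the dimension drops, or $\bG_R=\bG$ and the index drops. Only boundedly many blocks of $N_\Gamma(R)/R$ are involved, and they have bounded defect. As $X(R)(R'/R)=X(R')$ for $R\trianglelefteq R'$, each block component of $X(R)$ satisfies the hypothesis of (b) with a bounded value of $e$. The claim follows by induction.

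\smallskip\noindent
\textbf{Claim 2.} \emph{Let $X$ be as in {\rm(b)} and let $n$ be an integer. If the non-projective indecomposable summands of $X^i$ have bounded length for all $i\neq n$, then all terms of $X$ have bounded length.}

By \eqref{eq:head}, the number of indecomposable projective summands of $X^i$ is at most the length of $H^i(X)\oplus X^{i+1}$, and also at most that of $H^i(X)\oplus X^{i-1}$. With Claim~1, this bounds $X^i$ for $i>n$ by downward induction and for $i<n$ by upward induction. The length of $X^n$ is at most that of $X^{n-1}\oplus H^n(X)\oplus X^{n+1}$. This proves the claim.

\smallskip
By Claim 2, (a) implies (b). To prove (a), let $U$ be an indecomposable admissible module with vertex $R\neq1$. If $GR<\Gamma$, then $U$ is a summand of a module induced from an indecomposable admissible module for $GR$, and induction applies. So we may assume that $\Gamma=G\rtimes R$.

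Then $N_\Gamma(R)/R=C_G(R)$. By Green's theorem, $U(R)$ is induced from $P(E)$ for a simple $k\bG_R^F$-module $E$, which is unique up to conjugacy. Put $\lambda(U)=\lambda(E)$, computed in $\bG_R$. We use a further induction on $n=\lambda(U)\leq\dim\bG$, for all complements $R$ simultaneously.

Choose $v$ of length $n$ in the Weyl group of $\bG_R$ such that $P(E)$ occurs in $\cC_v$. There is a Borel subgroup $\bT_0\bU_0$ of $\bG_R$, with $\bT_0$ $F$-stable and $\bT_0^F\cong T_v$, such that $Y(v)\cong Y(\bU_0,1)$. By Proposition~\ref{prop:DL}(b), $|\bT_0^F|_\ell$ is bounded. A generic cocharacter of $\bT_0$ which is positive on $\bU_0$ defines an $R$-stable parabolic subgroup $\bV\bL$ of $\bG$ with $\bL=C_\bG(\bT_0)$ and $C_\bV(R)=\bU_0$. Put
\[\bH=[\bL,\bL]\,[Z(\bL)^\circ,R].\]
Since $C_\bL(R)^\circ=\bT_0$, we have $\bL=\bT_0\bH$, and both $\bT_0\cap\bH$ and $C_\bH(R)$ are finite. The group $\Gamma$ acts on $Y=Y(\bV,\bH)$, with $G$ acting by left multiplication and $R$ by automorphisms. The stabilizers in $G$ are $p$-groups. So the reduced form $X$ of $1_B\GG(Y)$ is a complex of admissible modules in degrees $0,\dots,2\dim Y$.

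\smallskip\noindent
\textbf{Claim 3.} \emph{Let $Q\leq\Gamma$ be an $\ell$-subgroup with $Y^Q\ne\emptyset$. Then $Y^Q$ is a disjoint union of boundedly many varieties $Y(\bV_1,\bH_1)$ for the group $\bG_Q$, each with $|(\bL_1/\bH_1)^F|=|\bT_0^F|$. The group $C_G(Q)$ permutes them with stabilizers $\bG_Q^F$. If $Q$ is a complement to $G$, each of them is a variety $Y(v')$ with $l(v')=n$.}

We compute in $\bG\rtimes R$. Let $R'$ be the image of $Q$ in $R$. If $Q$ fixes $g\bV$, then $g^{-1}Qg\leq\bV\rtimes R$. As $\bV$ is a locally finite $p$-group, we can choose $g$ in its coset so that $g^{-1}Qg=R'$. This determines $g$ modulo $\bV'=C_\bV(R')$, and $g^{-1}F(g)$ centralizes $R'$. The factor in $\bH$ of an element of $\bV\bH F(\bV)$ is unique, and $(\bV F(\bV))^{R'}=\bV'F(\bV')$ by \cite[\S3.A]{BDR17}. Therefore
\[Y^Q=\{g\in\bG\mid g^{-1}Qg=R',\ g^{-1}F(g)\in\bV'\,C_\bH(R')\,F(\bV')\}/\bV'.\]
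Split this variety according to the connected component of the coset $gC_\bG(R')$ which contains $g$, and according to the component $hC_\bH(R')^\circ$ of $C_\bH(R')$ which occurs. There are boundedly many pieces, and $C_G(Q)$ permutes them as asserted.

For a non-empty piece, Lang's theorem gives $g_1$ in the same component as $g$ with $g_1^{-1}F(g_1)=h$. Writing $g=xg_1$ with $x\in\bG_Q$ identifies the piece with $Y(\bV_1,\bH_1)$, where
\[\bV_1={}^{g_1}\bV',\qquad \bH_1={}^{g_1}C_\bH(R')^\circ,\qquad \bL_1={}^{g_1}C_\bL(R')^\circ={}^{g_1}\bT_0\cdot\bH_1 .\]
As $h$ centralizes $\bT_0$, the torus $\bL_1/\bH_1$ is $F$-equivariantly isogenous to $\bT_0$. So the two tori have the same number of rational points. If $R'=R$, then $\bH_1=1$ and $\bL_1$ is a maximal torus of $\bG_Q$. Moreover $h$ normalizes $F(\bU_0)$, so the piece has dimension $\dim\bU_0-\dim(\bU_0\cap F(\bU_0))=n$. This proves the claim.

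\smallskip
By Claim 3, Corollary~\ref{cor:Y} and \S\ref{ss:blocks}, the complex $X$ satisfies the hypothesis of (b) with a bounded value of $e$. Let $Q$ be a complement to $G$. Then $X(Q)$ is a reduced complex of projective $kC_G(Q)$-modules. Induction from a normal subgroup of $\ell$-power index preserves reduced complexes of projective modules. So, by Claim 3, $X(Q)$ is isomorphic to the $\Br_Q(1_B)$-component of a direct sum of complexes induced from complexes $\cC_{v'}$ with $l(v')=n$. Hence every summand of $X^i$ with vertex $Q$ has $\lambda<n$ if $i\neq n$.

For $Q=R$ one of the pieces is $Y(v)$, so $U\mid X^n$. For $i\neq n$, every non-projective indecomposable summand of $X^i$ has bounded length by one of our two inductions. By Claim 2 the length of $X^n$ is bounded, and so is that of $U$.
\end{proof}

\begin{Corollary}\label{cor:rank}
Let an $\ell$-group $D$ act on $\bG$ by automorphisms commuting with $F$, and let $b$ be a $D$-stable block of $kG$ of defect at most $d$. The following are bounded in terms of $\dim\bG$, $|D|$ and $d$:
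\begin{enumerate}
\item[\rm(a)] the length of $kGj$, for a primitive idempotent $j$ of $(kGb)^D$;
\item[\rm(b)] the dimensions of the indecomposable summands of $S_D$, for a $D$-stable simple module $S$ in $b$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For $\Gamma=G\rtimes D$, the module $kGj$ is an indecomposable summand of $kG=\Ind_D^\Gamma k$, so it is admissible. This gives (a). Part (b) follows because $S_D$ is a direct sum of modules $jS$, and $\dim jS=\dim\Hom_{kG}(kGj,S)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Main}(c)]
Apply Corollary~\ref{cor:rank}(a) to a defect group, acting by conjugation, and a source idempotent $i$. It bounds $\dim ikGi=\dim\End_{kG}(kGi)$. Now use Lemma~\ref{lem:rigid}.
\end{proof}

\section{Proof of Theorem \ref{Main}{\rm(b)}}

We carry out the reduction to quasi-simple groups for blocks $B$ of $kG$ in two settings at once:
\begin{enumerate}
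\item[(I)] $\ell$ is arbitrary and $|G|_\ell\leq\ell^d$;
\item[(II)] $\ell=2$ and $B$ has defect at most $d$.
\end{enumerate}
A block of a group $N$ is \emph{negligible} in setting (I) if $N$ is an $\ell'$-group, and in setting (II) if it has defect zero.

\begin{Lemma}\label{lem:torsion}
Let $S$ be the simple module in a negligible block $b$ of $kN$, and let $D$ be an $\ell$-group which acts on $N$ and fixes $b$. Then every indecomposable summand of $S_D$ with vertex $D$ is a torsion module.
\end{Lemma}

\begin{proof}
In setting (I) the group $N\rtimes D$ is $\ell$-soluble, and \S\ref{ss:sources} applies. In setting (II), $S_D$ is an endo-permutation module because $\End_k(S)=kNb$. We may assume that $\Br_D(b)\neq0$. Let $T/R$ be a Klein four section of $D$. Then $\Br_R(b)$ is a block of $C_N(R)$ of defect zero. It is also a nilpotent block of $C_N(R)\rtimes T/R$ with defect group $T/R$, and the source of its simple module represents the deflation-restriction of $S_D$ to $T/R$. By \cite[Theorem~1.1]{CEKL11}, a nilpotent block with Klein four defect group $E$ has source algebra $kE$. So this source is trivial, and we conclude by \S\ref{ss:sources}.
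\end{proof}

Consider the following condition on a family of blocks $b$ of groups $L$.
\begin{itemize}
\item[$(*)$] The Loewy length of $b$ is bounded in terms of $d$. If an $\ell$-group $D$ acts on $L$ and fixes a simple module $S$ in $b$, then the dimensions of the indecomposable summands of $S_D$ are bounded in terms of $d$ and $|D|$.
\end{itemize}

\begin{Proposition}\label{prop:red}
In either setting, suppose that $(*)$ holds for the non-negligible blocks of quasi-simple groups with centre of order prime to $\ell$. Then, for all blocks $B$ in that setting, the Loewy length and the dimensions of the sources of the simple modules are bounded in terms of $d$.
\end{Proposition}

\begin{proof}
We use induction on $d$, and first apply two operations as often as possible.

If $B$ covers a block of a normal subgroup which is not $G$-stable, we pass to its stabilizer by the Fong--Reynolds theorem. The simple $B$-modules are induced from the simple modules of the new block.

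If $B$ covers a $G$-stable negligible block of a non-central normal subgroup $N$, we may assume that $N\geq O_{\ell'}(Z(G))$. We then pass to a central $\ell'$-extension of $G/N$ by Fong's second reduction \cite[Theorem~6.8.13]{Lin18}. The simple $B$-modules are the modules $\tilde S_0\otimes S'$, where $S_0$ is the simple module in the negligible block and $S'$ is simple in the new block.

Both operations preserve the setting, the defect and the Morita equivalence class, and both decrease $|G:O_{\ell'}(Z(G))|$. Let $X$ be a source of a simple module in the original block, with vertex $D$. After any number of steps we have $X\mid V\otimes X'$, where $V$ is a torsion $kD$-module and $X'$ is an indecomposable summand with vertex $D$ of the restriction of a simple module in the current block, along some embedding of $D$. For the first operation this follows from Mackey's formula. For the second it follows from Lemma~\ref{lem:torsion}, since the classes of finite order form a subgroup of the Dade group. As $\dim V$ is bounded independently of the number of steps, we may assume that neither operation applies.

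If $O_\ell(G)\neq1$, induction applies to the blocks of $G/O_\ell(G)$ dominated by $B$. The simple modules and their sources are inflated, and the Loewy length is multiplied by at most $|O_\ell(G)|$.

So let $O_\ell(G)=1$. Then the generalized Fitting subgroup is $N=Z(G)L_1\cdots L_r$, where the $L_i$ are the components of $G$, and $Z(N)$ is an $\ell'$-group. The block $b_i$ of $L_i$ covered by $B$ is not negligible, since otherwise the second operation would apply to the normal closure of $L_i$. Hence $r\leq d$. The subgroup $G_0=\bigcap_iN_G(L_i)$ has index at most $d!$, and $G_0/N$ is soluble by Schreier's conjecture. Also $|G_0/N|_\ell\leq\ell^d$. In setting (II) this holds because all covered blocks are stable, so that each chief factor of $G$ of $2$-power order contributes its full order to the defect group.

The block of $N$ covered by $B$ is isomorphic to $\bigotimes_i b_i$, so it has bounded Loewy length. Along a chief series from $N$ to $G$, the Loewy length is unchanged by an $\ell'$-factor, and any other factor multiplies it by at most its order. So $B$ has bounded Loewy length.

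Finally, apply \eqref{eq:cliff} to $N$ and a simple $B$-module. Up to a character of $Z(G)$, the module $S_0$ is the outer tensor product of simple $kL_i$-modules $S_i$. By uniqueness of extensions, $(S_0)_D$ is the tensor product, over representatives $L_i$ of the $D$-orbits of components, of the modules tensor induced from $(S_i)_{N_D(L_i)}$. Tensor induction takes a direct sum of modules of bounded dimension to another such sum. So the indecomposable summands of $(S_0)_D$ have bounded dimension by $(*)$.

The other factor $S'$ is a simple module for a group $J$ with $|J|_\ell$ bounded, which has a soluble normal subgroup $J_0$ of index at most $d!$. Apply \eqref{eq:cliff} again, to $J_0\trianglelefteq J$. The first factor is covered by the result on $\ell$-soluble groups in \S\ref{ss:sources}, and the second has dimension at most $d!$. So $S'$ has a source of bounded dimension, and the proposition follows.
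\end{proof}

To deal with field automorphisms we use restriction of scalars, as in \cite{Ruh22}.

\begin{Lemma}\label{lem:scalars}
Let $\bG$ be simple and simply connected, let $\bG^F$ be quasi-simple, and let $D\leq\Aut(\bG^F)$. For some $m\leq|D|$ there is a Steinberg endomorphism $F'$ of $\bG'=\bG^m$ with $\bG'^{F'}\cong\bG^F$, such that the action of $D$ extends to an action on $\bG'$ by automorphisms of algebraic groups commuting with $F'$.
\end{Lemma}

\begin{proof}
By \cite[\S2.5]{GLS98}, $D=\tilde D/\langle F\rangle$, where $\tilde D$ is a group generated by bijective endomorphisms of $\bG$ which commute with $F$. Let $D_0\leq\tilde D$ be the subgroup of automorphisms of algebraic groups. Then $\tilde D/D_0$ is infinite cyclic, generated by a Steinberg endomorphism $F_0$, and $F\in F_0^mD_0$ with $m\leq|D|$. Put
\[\bG'=\{(h_i)_{i\in\mathbb Z}\in\bG^{\mathbb Z}\mid h_{i+m}=F(h_i)\},\]
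and identify it with $\bG^m$ by the coordinates $F_0^{-i}(h_i)$ for $0\leq i<m$. Let $F'$ send $(h_i)$ to $(h_{i+1})$, and let $x\in F_0^cD_0$ send $(h_i)$ to $(x(h_{i-c}))$. In the coordinates, $x$ acts by a permutation of the factors and by elements of $D_0$. It commutes with $F'$, and $F$ acts trivially. The fixed points of $F'$ are the constant sequences in $\bG^F$.
\end{proof}

\begin{Corollary}\label{cor:lie}
Condition $(*)$ holds for the blocks of defect at most $d$ of the quasi-simple groups of Lie type of bounded rank in characteristics other than $\ell$.
\end{Corollary}

\begin{proof}
Apart from finitely many exceptions, such a group is $\bG^F/Z$ with $\bG$ simple and simply connected and $|Z|$ bounded, and its automorphisms lift to $\bG^F$. The block lifts to a block of bounded defect. Now apply Proposition~\ref{prop:DL}(a), Lemma~\ref{lem:scalars} and Corollary~\ref{cor:rank}(b).
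\end{proof}

\begin{Corollary}\label{cor:sylow}
For the blocks of a finite group $G$, the Loewy length and the dimensions of the sources of the simple modules are bounded in terms of $|G|_\ell$.
\end{Corollary}

\begin{proof}
By the classification of finite simple groups and the order formulae, all but finitely many quasi-simple groups $L$ with $|L|_\ell\leq\ell^d$ are of Lie type in a characteristic other than $\ell$, and their rank is bounded. So Corollary~\ref{cor:lie} verifies the hypothesis of Proposition~\ref{prop:red} in setting (I).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Main}(b)]
Combine Corollary~\ref{cor:sylow} with Proposition~\ref{prop:feit}.
\end{proof}

\section{Proof of Theorem \ref{Main}{\rm(a)}}

From now on $\ell=2$. The main remaining case is that of classical groups of large rank. For these we show that the Bonnaf\'e--Rouquier equivalence changes sources only by torsion modules. The link between fixed-point dimensions and the Dade group used in Step~4 is that of \cite{BY07}.

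\begin{Proposition}\label{prop:classical}
Condition $(*)$ holds for the $2$-blocks of defect at most $d$ of the quasi-simple groups $L$ with centre of odd order which are classical groups of rank greater than $8$ in odd characteristic.
\end{Proposition}

\begin{proof}
Let $b$, $S$ and $D$ be as in $(*)$.

\smallskip\noindent
\textbf{Step 1: choice of the algebraic group.}
In types $B$, $C$ and $D$ let $\bG$ be the simply connected group. In type $A_{n-1}$ let $\bG=(\mathrm{SL}_n\times\mathbb G_m)/\mu$, where $\mu$ is the subgroup of order $n_{2'}$ of the centre of $\mathrm{SL}_n$, embedded diagonally. In all cases $Z(\bG)/Z(\bG)^\circ$ is a $2$-group. The endomorphisms used in Lemma~\ref{lem:scalars} extend to $\bG$, so the construction of that lemma applies. Put $G=\bG^F$, and let $K$ be the Sylow $2$-subgroup of $Z(G)$.

After replacing $L$ by a central extension with kernel of odd order, $L$ is normal in $G/K$ with cyclic quotient of odd order. The number of simple $k[G/K]$-modules lying over $S$ is odd, so $D$ fixes one of them, say $S_1$. Then $S_D\mid(S_1)_D$. A block of $G/K$ covering $b$ has the same defect and Loewy length as $b$. We may therefore assume that $L=G/K$. After restriction of scalars, we may also assume that $D$ acts on $\bG$ by automorphisms commuting with $F$.

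\smallskip\noindent
\textbf{Step 2: the Jordan decomposition.}
The block of $G$ above $b$ lies in the Lusztig series of a semisimple element $s$ of odd order in the dual group. The centralizer of $s$ is connected and is a Levi subgroup \cite[Proposition~13.16]{CE04}. It corresponds to a pair $(\bM,\zeta)$, where $\bM$ is an $F$-stable Levi subgroup of $\bG$ and $\zeta$ is a linear character of $M=\bM^F$ of odd order. The series determines this pair up to $G$-conjugacy, and the stabilizer of the pair in $G$ is $M$.

The only unipotent $2$-block of $M$ is the principal block \cite[Theorem~21.14]{CE04}. Let $f$ be its block idempotent twisted by $\zeta$. For a parabolic subgroup $\bV\bM$, put
\[Y=\{g\bV\mid g^{-1}F(g)\in\bV F(\bV)\}.\]
By \cite[\S11]{BR03}, $H^*_c(Y,k)f$ is concentrated in degree $\dim Y$. The resulting bimodule $H$ induces a Morita equivalence between $kMf$ and the sum of the blocks in the series of $s$. The left and right actions of $K$ on $H$ agree, so $b$ is Morita equivalent to the principal block of $M/K$. Hence $|M/K|_2\leq2^d$, and the Loewy length of $b$ is bounded by Corollary~\ref{cor:sylow}.

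\smallskip\noindent
\textbf{Step 3: a stable parabolic subgroup.}
Let $\Gamma=G\rtimes D$, and let $N$ be the stabilizer of $(\bM,\zeta)$ in $\Gamma$. Then $\Gamma=GN$ and $N\cap G=M$. We show that $\bV$ can be chosen $N$-stable.

Let $\Lambda$ be the cocharacter lattice of a maximal torus of $\bM$ modulo the coroot lattice of $\bM$. Through the norm map, $\zeta$ defines an $N$-invariant character $\tilde\zeta$ of $\Lambda$ of odd order. A root $\alpha$ of $\bG$ belongs to $\bM$ if and only if $\tilde\zeta(\alpha^\vee)=1$. If $\alpha$ does not belong to $\bM$, then $\tilde\zeta$ takes the value $\tilde\zeta(\alpha^\vee)^{|D|}\neq1$ on $\sum_{x\in N/M}x(\alpha^\vee)\in\Lambda$. This sum lies in the image of the coroot lattice of $\bG$, which is torsion-free because $\bM$ is a Levi subgroup. So the sum has infinite order, and $\alpha$ is non-trivial on the torus $C_{Z(\bM)^\circ}(N)^\circ$. A generic cocharacter of this torus gives the required $\bV$.

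\smallskip\noindent
\textbf{Step 4: the source of the bimodule.}
The group $\mathcal D=\{(x,y)\in\Gamma\times N\mid xy^{-1}\in G\}$ acts on $Y$ by $g\bV\mapsto xgy^{-1}\bV$. Put $X=\GG(Y)f$, a complex of $k\mathcal D$-modules with cohomology $H$. Let $\hat D$ be a Sylow $2$-subgroup of $N$. Then $K\leq\hat D$, the group $\hat D/K$ has bounded order, and $\Delta K$ acts trivially on $Y$.

We apply \cite[\S3.A]{BDR17} to $\bG\rtimes D$. A $2$-subgroup of $\mathcal D$ which fixes a point of $Y$ is conjugate to $\Delta R$ for some $R\leq\hat D$. The variety $Y^{\Delta R}$ is the Deligne--Lusztig variety of $C_\bG(R)$ attached to $C_\bV(R)$, and its dimension is
\[\delta(R)=\dim C_\bV(R)-\dim C_{\bV\cap F(\bV)}(R).\]
By \cite[\S4]{BDR17}, the series occurring in $\Br_R(f)$ again have the property that the connected centralizer of their semisimple label lies in the Levi subgroup dual to $C_\bM(R)^\circ$. So, by \cite[Theorem~11.7]{BR03}, the cohomology of $X(\Delta R)$ is concentrated in degree $\delta(R)$.

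It follows that all Brauer constructions of $X\otimes_kX^*$ have their cohomology in degree~$0$. By \S\ref{ss:perm}, this complex is homotopy equivalent to $H\otimes_kH^*$, which is therefore a relatively $\Delta\hat D$-projective $2$-permutation module. Since $H\mid H\otimes H^*\otimes H$, we obtain
\[H\mid\Ind_{\Delta\hat D}^{\mathcal D}V,\qquad\text{where }V=\Res_{\Delta\hat D}H,\]
and $V$ is an endo-permutation module for $\hat D/K$. Moreover $\End_k(V)(R)\cong\End_k(H^*(X(\Delta R)))$ for $K\leq R\leq\hat D$.

We claim that the sources of the indecomposable summands of $V$ are torsion modules. By \S\ref{ss:sources}, it suffices to show that $H^*(X(\Delta R))$ is a permutation module for every Klein four section $T/R$ of $\hat D$ with $K\leq R$. Let $R_1,R_2,R_3$ be the subgroups strictly between $R$ and $T$, and put $a_i=\delta(R_i)-\delta(T)\geq0$. Decomposing the $R$-fixed points in the Lie algebras of $\bV$ and $\bV\cap F(\bV)$ into eigenspaces for $T/R$ gives
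\[\delta(R)-\delta(T)=a_1+a_2+a_3 .\]
Let $C_i$ be the augmentation complex $k[T/R_i]\to k$ in degrees $-1$ and $0$. The Brauer constructions of $C_i$ have cohomology $k$, in degree $-1$ at the trivial subgroup of $T/R$ and at $R_i/R$, and in degree $0$ at the other subgroups. So all Brauer constructions of the complex of $k[T/R]$-modules
\[X(\Delta R)\otimes C_1^{\otimes a_1}\otimes C_2^{\otimes a_2}\otimes C_3^{\otimes a_3}\]
have their cohomology in degree $\delta(T)$. By \S\ref{ss:perm}, the cohomology of this complex is a permutation module. It is isomorphic to $H^*(X(\Delta R))$, which proves the claim. In particular, the indecomposable summands of $V$ have bounded dimension.

\smallskip\noindent
\textbf{Step 5: conclusion.}
The simple $kMf$-module corresponding to $S$ is $N$-stable, so it extends to a simple $kN$-module $S'$. As $\mathcal D/(1\times M)\cong\Gamma$, the module $H\otimes_{kM}S'$ is the extension of $S$ to $\Gamma$. By Step 4,
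\[H\otimes_{kM}S'\ \big|\ \Ind_{\hat D}^\Gamma(V\otimes\Res_{\hat D}S').\]
The group $N/K$ has Sylow $2$-subgroups of bounded order. So the indecomposable summands of $\Res_{\hat D}S'$ have bounded dimension by Corollary~\ref{cor:sylow}. By Mackey's formula, the same holds for $S_D$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Main}(a)]
By Propositions~\ref{prop:feit} and~\ref{prop:red}, it suffices to verify $(*)$ for the $2$-blocks $b$ of positive defect at most $d$ of the quasi-simple groups $L$ with centre of odd order. We may discard finitely many groups, in particular the covers of sporadic groups and the exceptional covers.
\begin{itemize}
\item \emph{Suppose that $L$ is of Lie type in characteristic $2$.} A block of positive defect then has maximal defect \cite[Theorem~6.18]{CE04}, so only finitely many groups occur.
\item \emph{Suppose that $L=\mathfrak A_n$ with $n\geq8$.} Here $\Aut(L)=\mathfrak S_n$, and $b$ is covered by a block $B$ of $\mathfrak S_n$ of defect at most $d+1$. The Loewy length of $b$ is at most that of $B$. Each $S_D$ is a summand of the restriction of a simple $B$-module along $D\to\mathfrak S_n$. So $(*)$ follows from Puig's theorem that his conjecture holds for symmetric groups \cite{Pui94}.
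\item \emph{Suppose that $L$ is of Lie type in odd characteristic.} If the rank is at most $8$, use Corollary~\ref{cor:lie}. Otherwise use Proposition~\ref{prop:classical}.
\end{itemize}
By the classification of finite simple groups there are no other cases.
\end{proof}

\end{document}
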